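\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\sC{{\mathsf C}}
\def\sD{{\mathsf D}}
\def\Var{\operatorname{Var}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\arsinh{\operatorname{arsinh}}

\begin{document}

\title[The height of non-intersecting polymers]{An exact solution for the height of\\ non-intersecting continuum polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$ stationary non-intersecting polymers in white noise, held together by the potential $c|x|$, we find the exact law of the height function at the origin. It is governed by a Heckman--Opdam measure. As $n\to\infty$ at fixed density we obtain Gaussian limit laws with explicit constants, for thermal fluctuations of variance of order $\log n$ and for sample-to-sample fluctuations of variance of order $\log^2 n$. We also find the limit law of the local density.
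\end{abstract}

\maketitle

\section{Introduction and summary}

Let $u(t,x,y)$ be the fundamental solution of the stochastic heat equation
\[
\partial_t u=\tfrac12\partial_y^2u+u\dot W,\qquad u(0,x,y)=\delta(x-y),
\]
driven by space-time white noise. It is the partition function of a continuum directed polymer. O'Connell and Warren \cite{ow} constructed the partition functions of $n$ polymers which feel the same noise and may not intersect. They showed that these equal $\det[u(t,x_i,y_j)]$ when the endpoints are distinct. From the case of coinciding endpoints they built a sequence of layers $u_1=u,u_2,\ldots$, which they expected to reveal an integrable structure. The layers are now known to be continuous and positive \cite{lw}, and up to constants their logarithms form the KPZ line ensemble \cite{ch,nica}.

These results concern partition functions. An older question concerns the polymers themselves, when there are enough of them to form a gas of positive density \cite{kardar,ek}. The height function counts the polymers on one side of a given point. Without noise its variance is logarithmic in the size of the system. With noise the gas is believed to lie in the glass phase of the Cardy--Ostlund model \cite{co,gll}, which Toner and DiVincenzo \cite{td} predicted to be \emph{super-rough}. This means that thermal fluctuations keep a logarithmic variance, while the thermal average of the height varies between samples with a variance of order $\log^2$. The coefficient has been computed to two loops near the transition \cite{rlw}. On the rigorous side, Garban and Sep\'ulveda \cite{gs} proved a free-field lower bound for the random-phase sine-Gordon model at high temperature. Duits and Van Peski \cite{dv} found an integrable dimer model with independent weights, and analysed its free energy and turning points. Neither paper determines the height fluctuations in the glass phase.

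We show here that, for a suitable confining potential, the law of the height can be computed exactly for every $n$, and we deduce its limiting behaviour.

Let $B_1,\ldots,B_n$ be independent two-sided standard Brownian motions. Put $\psi_1=e^{B_1}$ and
\[
\psi_i(x)=e^{B_1(x)}\int_0^x e^{(B_2-B_1)(z_1)}\int_0^{z_1}\cdots\int_0^{z_{i-2}}e^{(B_i-B_{i-1})(z_{i-1})}\,dz_{i-1}\cdots dz_1,
\]
with oriented integrals. On $\Lambda_n=\{x_1<\cdots<x_n\}$ the determinant $\det[\psi_i(x_j)]$ is positive: it is the Gelfand--Tsetlin integral by which \cite{ow} expresses $n$-polymer weights through the layers, with $u_k$ replaced by $e^{B_k}$. Barraquand and Le Doussal \cite{bl} identified it as the stationary weight of the endpoints of $n$ very long polymers. The convergence of the increments of the $\log u_k$ to independent Brownian motions, as $t\to\infty$, is proved in \cite{ds}. We take this stationary weight as the definition of the model.

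The positions at time zero of $n$ bi-infinite polymers are weighted by two independent such determinants, one for the past and one for the future \cite{bl}. We confine the polymers by applying the potential $c|x|$, $c>0$, at that time. Thus, with $\tilde\psi_i$ built from independent Brownian motions $\tilde B_i$, the \emph{quenched measure} on $\Lambda_n$ is
\begin{equation}\label{Q}
Q(dx)=\frac1Z\det[\psi_i(x_j)]\det[\tilde\psi_i(x_j)]\prod_{j=1}^n e^{-c|x_j|}\,dx_j .
\end{equation}
We write $\langle\cdot\rangle$ and $\Var_Q$ for its mean and variance, and $\E$ and $\Var$ for those of the disorder $(B,\tilde B)$. The height at the origin is $N=\#\{j:x_j>0\}$. The one-point density of $Q$ at the origin, a random variable, is denoted by $\rho_n$.

Set $\theta=2c$. For real vectors $\ell,\ell'$ let $\Sigma\ell$ be the sum of the coordinates, and put
\[
\sC(\ell,\ell')=\prod_{j,k}2\cosh\frac{\ell_j-\ell_k'}2,\qquad
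\sD(\ell)=\prod_{j\ne k}\Big|2\sinh\frac{\ell_j-\ell_k}2\Big| .
\]
Define $\Psi_{\mu_1}(\ell)=e^{\mu_1\ell}$ on $\R$ and, for $\ell\in\R^m$,
\begin{equation}\label{HO}
\Psi_{\mu_1,\ldots,\mu_m}(\ell)=\int_{\Lambda_{m-1}}e^{\mu_m(\Sigma\ell-\Sigma\ell')}\,
\frac{\sD(\ell')^\theta}{\sC(\ell,\ell')^\theta}\,\Psi_{\mu_1,\ldots,\mu_{m-1}}(\ell')\,d\ell'.
\end{equation}
This is the recursion of Halln\"as and Ruijsenaars \cite{hr} for the eigenfunctions of the hyperbolic Calogero--Sutherland system. Up to normalisation they are Heckman--Opdam hypergeometric functions \cite{bcdk}, although we use only \eqref{HO}. Our first result is the following.

\begin{thm}\label{exact}
For every $n\ge1$ and $c>0$ there is a function $\ell\in\Lambda_n$ of the disorder with these properties.
\begin{enumerate}
\item[(i)] Under $Q$, the height $N$ has the law of a sum of independent Bernoulli variables with means $p_j=1/(1+e^{-\ell_j})$.
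\item[(ii)] The vector $\ell$ has density
\begin{equation}\label{Pi}
\Pi(\ell)=\Big(\frac{\Gamma(2c)}{\Gamma(c)^2}\Big)^{n^2}\Psi_0(\ell)^2\,\sD(\ell)^\theta\prod_{j=1}^n\Big(2\cosh\frac{\ell_j}2\Big)^{-\theta}.
\end{equation}
\item[(iii)] $\rho_n=\sum_j s_jp_j(1-p_j)$, where the $s_j$ are independent Gamma$(\theta)$ variables, independent of $\ell$.
\end{enumerate}
\end{thm}

The measure \eqref{Pi} is a relative of the Heckman--Opdam processes of Borodin and Gorin \cite{bg}. It is unusual in that its Jack parameter $\theta$ is set by the external potential. One consequence, proved in Section~\ref{norm}, is the exact relation
\begin{equation}\label{ward}
\theta^2\Var\langle N\rangle=\theta\,\E\Var_QN=\E\rho_n .
\end{equation}
So the sample-to-sample variance is the \emph{square} of the mean thermal variance, divided by the mean density. This is the source of the squared logarithm.

Our second result describes the limit in which the density at the origin stays finite and positive. For $\rho>0$ let
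\[
\alpha(\rho)=\pi\int_0^\rho\sqrt{\pi^2+1/r}\,dr=\arsinh(\pi\sqrt\rho)+\pi\sqrt{\rho(1+\pi^2\rho)} .
\]
This is an increasing bijection of $(0,\infty)$.

\begin{thm}\label{limit}
Fix $\rho>0$ and put $\alpha=\alpha(\rho)$. Let $n\to\infty$ and $c\log n\to\alpha$.
\begin{enumerate}
\item[(i)] The law of $(\langle N\rangle-n/2)/\log n$ converges to a centred Gaussian law of variance $\rho/(4\alpha^2)$, and
\[
\Var\langle N\rangle\sim\frac{\rho}{4\alpha^2}\log^2n .
\]
\item[(ii)] $\Var_QN/\log n\to\rho/(2\alpha)$ in $L^1$. The $Q$-law of $(N-\langle N\rangle)/\sqrt{\log n}$ converges, in probability, to a centred Gaussian law of this variance.
\item[(iii)] $\E\rho_n\to\rho$ and, for $\lambda\ge0$,
\[
\E e^{-\lambda\rho_n}\to\exp\big(-4\rho\arsinh^2(\sqrt\lambda/2)\big).
\]
\end{enumerate}
\end{thm}

By Brownian scaling a change in the strength of the noise amounts to a change in $\rho$, so all positive temperatures are covered. The constant in (i) tends to $1/(16\pi^2)$ in the strong-disorder limit $\rho\to0$. The theorem concerns the point at which the potential has its (vanishingly small) kink. We do not prove the corresponding statement for height differences in a translation-invariant gas.

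The proofs run as follows. The $\ell_j$ come from the roots of $\det(A^++zA^-)$, where $A^\pm$ are independent matrices of log-gamma polymer type. We transform the two arrays of weights into the integration variables of \eqref{HO} by local moves, in the spirit of the geometric RSK correspondence \cite{osz}. The existence of such coordinates was suggested by the positive parametrisations of Fock and Goncharov \cite{fg}. The resulting Cauchy identity expresses $\Var\langle N\rangle$ as a norm in a reproducing kernel Hilbert space, as in Parzen's treatment of minimum variance estimation \cite{parzen}. We bound this norm below by a Cram\'er--Rao inequality, and above by an extension argument from complex analysis. The two bounds agree, and their agreement forces the limit laws.

The paper is organised in the same order. Section~\ref{duf} determines the law of $A^\pm$, and Section~\ref{moves} contains the local moves and the proof of Theorem~\ref{exact}. The Hilbert space is set up in Section~\ref{norm}, and Theorem~\ref{limit} is proved in Section~\ref{proof}. Section~\ref{amp} is a non-rigorous comparison with the physics literature.

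\section{Stationary polymers and a matrix Dufresne identity}\label{duf}

The $\psi_i$ grow subexponentially, so we may define $n\times n$ matrices
\[
A^+_{ij}=\int_0^\infty\psi_i\tilde\psi_j\,e^{-cx}dx,\qquad A^-_{ij}=\int_{-\infty}^0\psi_i\tilde\psi_j\,e^{cx}dx .
\]
The Cauchy--Binet formula and $\psi_i(0)=\tilde\psi_i(0)=1_{i=1}$ give
\begin{equation}\label{cb}
\langle z^{n-N}\rangle=\frac{\det(A^++zA^-)}{\det(A^++A^-)},\qquad \rho_n=\big((A^++A^-)^{-1}\big)_{11}.
\end{equation}
Reflecting the Brownian motions shows that $\check A^-=[(-1)^{i+j}A^-_{ij}]$ is an independent copy of $A^+$.

A \emph{box} is a pair $v=(i,j)\in\{1,\ldots,n\}^2$. It has size $m=\min(i,j)$ and lies on the diagonal $d=i-j$. For a matrix $A$, let $A_v$ be the $m\times m$ block of consecutive rows and columns whose lower right corner is $v$. Put $\tau_v=\det A_v$, $\tau_{i0}=\tau_{0j}=1$, and
\[
g_{ij}(A)=\frac{\tau_{i-1,j}\,\tau_{i,j-1}}{\tau_{ij}\,\tau_{i-1,j-1}} .
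\]
The minor $\tau_{ij}$ is affine in $A_{ij}$ with slope $\tau_{i-1,j-1}$, and otherwise involves only entries above and to the left. Hence $A\mapsto(g_v)$ is a diffeomorphism from the matrices with all $\tau_v>0$ onto $(0,\infty)^{n^2}$.

Define $\tau^*_v$ as the determinant of the following modification of $A_v$. If $i>j$, take its first row from the preceding row of $A$. If $i<j$, take its first column from the preceding column of $A$. If $i=j$, replace its first row by $(1,0,\ldots,0)$.

\begin{lem}\label{plucker}
$\tau^*_{ij}/\tau_{ij}=\sum_{r=0}^{m-1}g_{i-r,j-r}$.
\end{lem}

\begin{proof}
By transposition we may assume $i\ge j$. Regard $(1,0,\ldots,0)$ as row $0$ of $A$. The case $m=1$ is immediate. For $m\ge2$, restrict all rows to the first $m$ columns. Apply the three-term Pl\"ucker relation to the rows $d$, $d+1$, $i$ and the vector $(0,\ldots,0,1)$, holding the rows $d+2,\ldots,i-1$ fixed. It reads
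\[
\tau^*_{ij}\tau_{i-1,j-1}-\tau_{ij}\tau^*_{i-1,j-1}=\tau_{i-1,j}\tau_{i,j-1}.
\]
Divide by $\tau_{ij}\tau_{i-1,j-1}$ and sum along the diagonal.
\end{proof}

For $n=1$ the next statement is Dufresne's identity. In general it is a version of results in \cite{oy,chhaibi}. We give a direct proof, based on a skew-symmetry condition of the kind studied in \cite{oo}.

\begin{prop}\label{dufresne}
Almost surely all $\tau_v(A^+)$ are positive, and the $g_v(A^+)$ are independent Gamma$(c)$ variables.
\end{prop}

\begin{proof}
Consider the linear Stratonovich equation
\[
dA_{ij}=A_{ij}\circ d(B_i+\tilde B_j)+\big(A_{i-1,j}+A_{i,j-1}-cA_{ij}+1_{i=j=1}\big)dx,
\]
where entries with an index $0$ vanish. Let $b(x)$ be the lower triangular matrix in which $b_{ij}$ is the function $\psi_{i-j+1}$ built from $B_j,\ldots,B_i$, and define $\tilde b$ likewise. By variation of constants and time reversal, $A(x)$ has the law of
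\[
e^{-cx}b(x)A(0)\tilde b(x)^{T}+\Big[\int_0^x\psi_i\tilde\psi_j\,e^{-cy}dy\Big]_{i,j}.
\]
So $A(x)$ converges in law to $A^+$ from any initial condition. It suffices to show that the stated law is stationary.

While the minors are positive, differentiating the determinant gives
\[
d\log\tau_v=\sum dB_r+\sum d\tilde B_{r'}+(\tau^*_v/\tau_v-cm)\,dx,
\]
where the sums run over the rows and columns of $A_v$. Put $\xi_v=\log g_v$. By Lemma~\ref{plucker},
\begin{equation}\label{xi}
d\xi_v=-d\beta_{d(v)}-\sum_{v'}a_{vv'}(e^{\xi_{v'}}-c)\,dx .
\end{equation}
Here $\beta_0=B_1+\tilde B_1$, and $\beta_d=B_{d+1}-B_d$, $\beta_{-d}=\tilde B_{d+1}-\tilde B_d$ for $d>0$. The coefficients are $a_{vv}=1$, together with $a_{vv'}=2$ or $-1$ when $v'$ has a smaller coordinate sum than $v$ and lies on the same or an adjacent diagonal, respectively. All others vanish.

Each $e^{-\xi_v}$ solves a linear equation with positive source, whose coefficients involve only earlier boxes. So \eqref{xi} does not explode. The covariance matrix of its noise is $a+a^T$. Hence, with $\mathcal U=\sum_v(e^{\xi_v}-c\xi_v)$, its generator is
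\[
F\mapsto\sum_{v,v'}a_{vv'}\,e^{\mathcal U}\partial_{v'}\big(e^{-\mathcal U}\partial_vF\big).
\]
This integrates to zero against $e^{-\mathcal U}d\xi$ for all $F\in C_c^\infty$. By Echeverr\'ia's theorem \cite[Theorem 4.9.17]{ethier}, a probability measure with this property is stationary for a well-posed martingale problem. The normalisation of $e^{-\mathcal U}d\xi$ is the stated law.
\end{proof}

\section{Local moves}\label{moves}

Write $g_v^+=g_v(A^+)$ and $g_v^-=g_v(\check A^-)$. These are $2n^2$ independent Gamma$(c)$ variables. For a box $v=(i,j)$ put $\zeta=(-1)^dz$ and
\[
\tau_v(z)=\tau_v(A^++zA^-),\qquad f_v(z)=(1-z)^{1_{i=j}}g_v(A^++zA^-),\qquad \chi_v=\sum_{r=0}^{m-1}f_{i-r,j-r}.
\]
As a polynomial in $\zeta$, $\tau_v(z)$ has constant term $\tau_v(A^+)$ and leading term $\tau_v(\check A^-)\zeta^m$. The numerator of $f_v$ has degree $2m-1$, and each of its factors has positive leading coefficient in $-\zeta$. Therefore
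\begin{equation}\label{ends}
f_v(0)=g_v^+,\qquad f_v(\infty)=-g_v^- .
\end{equation}
By Lemma~\ref{plucker}, $\chi_v\tau_v$ is a polynomial.

\begin{prop}\label{local}
Almost surely, for every box $v$ there are $\ell^v\in\Lambda_m$ and $s^v\in(0,\infty)^m$ such that
\[
\tau_v(z)=\tau_v(0)\prod_{k=1}^m(1+\zeta e^{-\ell^v_k}),\qquad
\chi_v(z)=\chi_v(\infty)+\sum_{k=1}^m\frac{s^v_k}{1+\zeta e^{-\ell^v_k}} .
\]
Let $\mathcal Y\subset\{1,\ldots,n\}^2$ be a Young diagram, and let $(\ell^d,s^d)$ be the data of its last box on the diagonal $d$ (empty if there is none). These data are functions of $(g_v^\pm)_{v\in\mathcal Y}$. Their joint density with respect to $\prod d\ell\,d\log s$ is
\begin{equation}\label{quiver}
\frac{1}{\Gamma(c)^{2|\mathcal Y|}\,\sC(\ell^0,0)^{\theta}}\prod_d\bigg(\frac{\sD(\ell^d)^\theta}{\sC(\ell^d,\ell^{d+1})^\theta}\prod_k(s_k^d)^\theta e^{-s_k^d}\bigg),
\end{equation}
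where $0$ is regarded as a vector with one coordinate.
\end{prop}

\begin{proof}
We add one box $v=(i,j)$ at a time, starting from the empty diagram. Let $(\ell',s')$ be the data of $v'=(i-1,j-1)$. Let $\xi$ be the list of coordinates of $\ell^{d-1}$ and $\ell^{d+1}$, which belong to $(i-1,j)$ and $(i,j-1)$, with $0$ appended if $d=0$. This list has length $2m-1$. With $P(\zeta)=\tau_v(z)/\tau_v(0)$ and $g^\pm=g_v^\pm$,
\begin{equation}\label{f}
\chi_v-\chi_{v'}=f_v=g^+\frac{\prod_{a}(1-\zeta e^{-\xi_a})}{P(\zeta)\prod_{k<m}(1+\zeta e^{-\ell_k'})}.
\end{equation}
Since $\chi_vP$ is a polynomial, the residues at $\zeta=-e^{\ell'_k}$ cancel:
\begin{equation}\label{res}
s_k'P(-e^{\ell'_k})=-g^+\frac{\prod_a(1+e^{\ell_k'-\xi_a})}{\prod_{l\ne k}(1-e^{\ell'_k-\ell_l'})}.
\end{equation}
Thus $P(-e^{\ell'_k})$ has sign $(-1)^k$. Also $P(0)=1$, and by \eqref{ends} the leading coefficient of $P$ is $(g^+/g^-)e^{\Sigma\ell'-\Sigma\xi}$. These $m+1$ conditions determine $P$. They force it to have roots $-e^{\ell_k}$ with
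\begin{equation}\label{inter}
\ell_1<\ell_1'<\ell_2<\cdots<\ell'_{m-1}<\ell_m,\qquad \log(g^-/g^+)=\Sigma\ell+\Sigma\ell'-\Sigma\xi .
\end{equation}
Put $h=\sqrt{g^+g^-}$ and $S(x)=|2\sinh(x/2)|$. Taking residues in \eqref{f} and using \eqref{inter}, we find
\begin{equation}\label{ss}
s_k=\frac{h\,\sC(\ell_k,\xi)}{\prod_{l\ne k}S(\ell_k-\ell_l)\prod_lS(\ell_k-\ell'_l)},\qquad
s'_k=\frac{h\,\sC(\ell'_k,\xi)}{\prod_{l\ne k}S(\ell'_k-\ell'_l)\prod_lS(\ell'_k-\ell_l)} .
\end{equation}
In particular $s_k>0$, which proves the first assertion for $v$.

Fix $\xi$. By \eqref{res} and \eqref{inter}, the map $(\ell',s',g^+,g^-)\mapsto(\ell,\ell',h)$ is a bijection onto the triples with $\ell,\ell'$ interlacing and $h>0$. The map from such triples to $(\ell,s)\in\Lambda_m\times(0,\infty)^m$ is also a bijection. Indeed, $(\ell,s)$ prescribes the values of the polynomial $(g^+)^{-1}\prod_l(1+\zeta e^{-\ell'_l})$ at the $m$ points $-e^{\ell_k}$, with signs $(-1)^{k-1}$. The unique interpolant of degree at most $m-1$ has a root in each gap and is positive at $0$.

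To find the Jacobian, let
\[
r_k=\log h-\sum_l\log S(\ell_k-\ell_l'),\qquad r'_l=\log h-\sum_k\log S(\ell_k-\ell'_l).
\]
Then $\log s_k-r_k$ depends only on $\ell$, and $\log s'_l-r'_l$ only on $\ell'$. Since $d\log S(\ell_k-\ell'_l)\wedge d(\ell_k-\ell'_l)=0$,
\[
\sum_kdr_k\wedge d\ell_k=\sum_ldr'_l\wedge d\ell'_l+d\log h\wedge d(\Sigma\ell-\Sigma\ell').
\]
Take the $m$th exterior power and use \eqref{inter}. This gives the equality of measures
\[
d\ell\,d\log s=d\ell'\,d\log s'\,d\log g^+\,d\log g^- .
\]
Finally, evaluating \eqref{f} at $0$ and $\infty$, and multiplying out \eqref{ss},
\[
\Sigma s=\Sigma s'+g^++g^-,\qquad
\frac{\sD(\ell)}{\sC(\ell,\xi)}\prod_ks_k=h\,\frac{\sD(\ell')}{\sC(\ell',\xi)}\prod_ks_k' .
\]
The pair $(\log g^+,\log g^-)$ is independent of the old data and has density $\Gamma(c)^{-2}h^\theta e^{-g^+-g^-}$. So these identities carry \eqref{quiver} for the old diagram to \eqref{quiver} for the new one.
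\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Take $\mathcal Y$ to be the whole square, with $\ell=\ell^{(n,n)}$ and $s=s^{(n,n)}$. Part (i) follows from \eqref{cb}. Integrating out all other variables in \eqref{quiver} gives (ii), and shows that $s$ has the law stated in (iii). By Lemma~\ref{plucker}, $\chi_{nn}(z)=(1-z)((A^++zA^-)^{-1})_{11}$. Hence $\rho_n=-\chi_{nn}'(1)=\sum_js_jp_j(1-p_j)$.
\end{proof}

The same computation gives a Cauchy identity. Closely related integrals appear in the theory of Baxter operators \cite{hallnas,bcdk}. Put $G(a)=\Gamma(c+a)\Gamma(c-a)/\Gamma(c)^2$.

\begin{cor}\label{cauchy}
If all $\mu_i,\nu_j$ have real parts in $(-c/2,c/2)$, then
\[
\E\,\frac{\Psi_\mu(\ell)\Psi_\nu(\ell)}{\Psi_0(\ell)^2}=\prod_{i,j=1}^nG(\mu_i+\nu_j).
\]
\end{cor}

\begin{proof}
We have $\Sigma\ell^v=\log[\tau_v(A^+)/\tau_v(\check A^-)]$ and $\prod_jg_{ij}=\tau_{i-1,n}/\tau_{in}$. So
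\[
\prod_j(g_{ij}^-/g_{ij}^+)=\exp\big(\Sigma\ell^{(i,n)}-\Sigma\ell^{(i-1,n)}\big),
\]
and similarly for columns. By \eqref{quiver}, the arrays $(\ell^{(i,n)})_i$ and $(\ell^{(n,j)})_j$ are conditionally independent given $\ell$. By \eqref{HO}, the left side of the identity is therefore $\E\prod_{i,j}(g^-_{ij}/g^+_{ij})^{\mu_i+\nu_j}$, which equals the right side.
\end{proof}

\section{The variance as a norm}\label{norm}

We write $\ell+t$ for the translate of all coordinates by $t$, and set
\[
X(\ell)=\theta\sum_j(p_j-\tfrac12)=\theta\big(\langle N\rangle-\tfrac n2\big),\qquad
\Theta(\ell)=\theta\sum_jp_j(1-p_j)=\theta\Var_QN .
\]
These are bounded functions, and $\Theta(\ell+t)=\frac{d}{dt}X(\ell+t)$. By \eqref{HO}, $\Psi_\mu(\ell+t)=e^{t\Sigma\mu}\Psi_\mu(\ell)$. Hence
\begin{equation}\label{shift}
\Pi(\ell+t)=\Pi(\ell)\exp\Big(-\int_0^tX(\ell+r)\,dr\Big).
\end{equation}
It follows that, for every integrable $F$,
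\begin{equation}\label{ibp}
\frac{d}{dt}\,\E F(\ell+t)\Big|_{t=0}=\E[XF].
\end{equation}
The choices $F=1$ and $F=X$ give $\E X=0$ and $\E X^2=\E\Theta$. Together with Theorem~\ref{exact}(iii), this proves \eqref{ward}.

Let
\[
L_\mu=\frac{\Psi_\mu(\ell)}{\Psi_0(\ell)\prod_iG(\mu_i)^n},\qquad
w_c(t)=\frac{|t|e^{-c|t|}}{1-e^{-|t|}},\qquad
v_\mu(t)=\sum_i\frac{e^{\mu_it}-1}{t}.
\]
The integral formula for $(\log\Gamma)''$ gives $(\log G)''(a)=\int_\R e^{at}w_c(t)\,dt$. So Corollary~\ref{cauchy} and \eqref{ibp} yield
\begin{equation}\label{kernel}
\E L_\mu=1,\qquad\E[XL_\mu]=\Sigma\mu,\qquad
\E[L_\mu\overline{L_\nu}]=\exp\int_\R v_\mu\overline{v_\nu}\,w_c\,dt .
\end{equation}

\begin{lem}\label{complete}
The functions $L_{iu}$, $u\in\R^n$, span a dense subspace of $L^2(\Pi)$.
\end{lem}

\begin{proof}
We prove the following by induction on $m$: if $\int_{\Lambda_m}|\varphi|\Psi_0<\infty$ and $\int_{\Lambda_m}\varphi\Psi_{iu}=0$ for all $u\in\R^m$, then $\varphi=0$. The lemma follows on taking $\varphi=F\Pi/\Psi_0$ with $F\in L^2(\Pi)$. The case $m=1$ is Fourier uniqueness.

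For $m\ge2$, Fubini's theorem and the inductive hypothesis give
\[
\int\varphi(\ell)e^{ia\Sigma\ell}\,\sC(\ell,\ell')^{-\theta}d\ell=0
\]
for each $a\in\R$ and almost all $\ell'$. Changing $\ell'$ multiplies $\sC(\ell,\ell')$ by a factor bounded above and below uniformly in $\ell$. So the integral converges absolutely, and vanishes, for all $\ell'\in\R^{m-1}$. With $t_k=1-e^{-\ell'_k}$,
\[
\cosh\tfrac12(\ell_j-\ell_k')=e^{\ell_k'/2}\cosh(\ell_j/2)\,(1-p_jt_k).
\]
Thus the finite measure $\eta=\varphi(\ell)\,\sC(\ell,0)^{-(m-1)\theta}d\ell$ annihilates $e^{ia\Sigma\ell}$ times any Taylor coefficient, at $t=0$, of $\prod_{j\le m,\,k<m}(1-p_jt_k)^{-\theta}$. By the Cauchy identity for Jack polynomials \cite[VI.10]{macdonald}, these coefficients span the space $\mathcal S$ spanned by the Jack polynomials $P_\lambda(p_1,\ldots,p_m)$, of parameter $1/\theta$, for which $\lambda$ has fewer than $m$ parts. By Fourier uniqueness, for almost every $r$ the slice $\eta_r$ of $\eta$ on $\{\Sigma\ell=r\}$ annihilates $\mathcal S$.

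The remaining Jack polynomials are divisible by $p_1\cdots p_m$. On the slice we have $\prod p_j=e^r\prod(1-p_j)$, so for $r\ne0$ the product $p_1\cdots p_m$ agrees there with a symmetric polynomial of lower degree. By induction on the degree, every symmetric polynomial agrees on the slice with an element of $\mathcal S$. Since $p\in[0,1]^m$, the Stone--Weierstrass theorem gives $\eta_r=0$.
\end{proof}

For a function $F$ on $\R^n$, let $\|F\|_*\in[0,\infty]$ be the supremum of $|\mathcal LF|$ over all functionals
\begin{equation}\label{functional}
\mathcal LF=\sum_ka_kF(u^k)\quad\text{(a finite sum)}\qquad\text{with}\qquad \Big\|\sum_ka_kL_{iu^k}\Big\|_{L^2(\Pi)}\le1 .
\end{equation}
By \eqref{kernel} and Lemma~\ref{complete},
\begin{equation}\label{varnorm}
\E X^2=\|\Sigma u\|_*^2 .
\end{equation}

To bound such norms, consider the functions
\[
f(u)=\int_\R k_f(t)\,\frac{e^{iut}-1}{it}\,dt,\qquad k_f\in L^2(dt/w_c),
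\]
with inner product $(f,g)=\int k_f\overline{k_g}/w_c$. Write $[f](u)=\sum_{j=1}^nf(u_j)$.

\begin{lem}\label{fock}
We have $\|[f]\|_*^2\le(f,f)$. If $F_x$ is a continuous family of such functions on a compact interval $I$, and $\omega$ is bounded, then
\[
\Big\|\int_I\omega(x)e^{[F_x]}dx\Big\|_*^2\le\iint_{I^2}\omega(x)\overline{\omega(x')}\,e^{(F_x,F_{x'})}dx\,dx' .
\]
\end{lem}

\begin{proof}
For $v\in L^2(w_c)$ let $\mathcal E(v)=\sum_rv^{\otimes r}/\sqrt{r!}$ be the exponential vector in the Fock space over $L^2(w_c)$. By \eqref{kernel}, the map $L_{iu}\mapsto\mathcal E(v_{iu})$ extends to a linear isometry. Put $h=k_f/(iw_c)$. Then $[f](u)$ and $e^{[f](u)}$ are the bilinear pairings of $\mathcal E(v_{iu})$ with $h$ and with $\mathcal E(h)$, respectively. Both bounds now follow from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{limit}}\label{proof}

Both bounds on $\E X^2$ use the solution of one extremal problem for the limiting weight $w_0$. The conformal map that solves it is, in other coordinates, one used by Claeys and Wang \cite{cw}.

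\begin{lem}\label{extremal}
Let $\rho>0$ and $R=\alpha(\rho)/\pi$. There is an even continuous function $\sigma\ge0$, supported on $[-R,R]$, such that $\phi(t)=\int\sigma(u)e^{iut}du$ satisfies
\[
\phi(0)=\int_\R\phi^2w_0\,dt=\rho .
\]
Moreover, $f(u)=\int_\R\phi(t)w_0(t)\,t^{-1}\sin(ut)\,dt$ is bounded, and $f(u)=u$ on $[-R,R]$.
\end{lem}

\begin{proof}
Let $J(v)=v+\pi\rho\coth\pi v$. Its critical points in $|\im v|\le1/2$ are $\pm v_0$, where $\sinh\pi v_0=\pi\sqrt\rho$. They are simple, and $J(\pm v_0)=\pm R$. For $v=x+iy$ with $0<y<1/2$, the value $J(v)$ is real exactly when
\[
\cosh2\pi x=\cos2\pi y+\pi\rho\,y^{-1}\sin2\pi y .
\]
The right side decreases from $\cosh2\pi v_0$ to $-1$. So these points form an arc $\mathcal A$ from $-v_0$ to $v_0$, along which $J$ increases from $-R$ to $R$.

Also $J(x+i/2)=x+\pi\rho\tanh\pi x+i/2$. By the argument principle, $J$ maps the part of the strip $0<y<1/2$ outside $\mathcal A$ conformally onto that strip. Likewise it maps the region between $[-v_0,v_0]$ and $\overline{\mathcal A}$ conformally onto the upper half-plane. Call the inverse maps $v_1$ and $v_2$. Then $u-v_1(u)$ and $v_2(u)$ are bounded. On $[-R,R]$ we have $v_2=\overline{v_1}$, and elsewhere on $\R$ both are real.

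Put $\sigma=\pi^{-1}\im v_1$ on $\R$. On $[-R,R]$ it is $\sqrt{R^2-u^2}$ times an analytic function, so $\sigma'\in L^1$ and $\phi(t)=O(|t|^{-3/2})$. We claim that
\[
v_2(u)=-i\int_0^\infty\phi(t)e^{iut}dt=\int\frac{\sigma(u')\,du'}{u-u'},\qquad
u-v_1(u)=\int_0^\infty\phi(t)\frac{\sin(t(u-i/2))}{\sinh(t/2)}\,dt .
\]
In each identity the imaginary parts are bounded and agree on the boundary, and the real parts vanish on the imaginary axis. This proves the claim. Since $v_2(u)\sim\rho/u$ at infinity, $\phi(0)=\rho$. For real $u$,
\[
\re(u-v_1+v_2)=\int_0^\infty\phi(t)\big(1+\coth\tfrac t2\big)\sin(ut)\,dt=f(u),
\]
which gives the assertions about $f$. Finally, $\phi(t)=-\int\sigma'(u)\,t^{-1}\sin(ut)\,du$. By Fubini's theorem, $\int\phi^2w_0=-\int\sigma'f=\int\sigma=\rho$.
\end{proof}

From now on $c\log n\to\alpha=\alpha(\rho)$. For $b>0$, the function $\beta(z)=\tanh(\pi z/4b)$ maps the strip $|\im z|<b$ conformally onto the unit disc. We will take $b=\eta c/2$ with $\eta$ close to $1$. Then, for fixed real $x\ne0$,
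\begin{equation}\label{edge}
1-|\beta(x)|=n^{-\pi|x|/(\eta\alpha)+o(1)} .
\end{equation}
So $|\beta(x)|^n$ passes from $0$ to $1$ at $|x|=\eta\alpha/\pi$. This is how $n$ enters both bounds.

\begin{prop}\label{lower}
For each $0<\rho'<\rho$ there are real functions $Y=Y_n\in L^2(\Pi)$ such that $Y(\ell+t)=Y(\ell)+t\rho'$ almost surely for each $t$, and
\[
\E[XY]=\rho',\qquad\limsup\E Y^2\le\rho' .
\]
\end{prop}

\begin{proof}
For $1\le r\le n$ and small $\epsilon>0$, let $\mu$ consist of the $r$th roots of $\epsilon$ followed by $n-r$ zeros. Then $\Sigma\mu=\epsilon1_{r=1}$, and $v_\mu=\epsilon t^{r-1}/(r-1)!+O(\epsilon^2)$ in $L^2(w_c)$. By \eqref{kernel}, $(r-1)!\,(L_\mu-1)/\epsilon$ converges in $L^2(\Pi)$ as $\epsilon\to0$. The limits $Y^{(r)}$ have the same Gram matrix as the monomials $t^{r-1}$ in $L^2(w_c)$, and
\[
\E[XY^{(r)}]=1_{r=1},\qquad Y^{(r)}(\ell+t)=Y^{(r)}(\ell)+t1_{r=1}.
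\]
Taking real parts of linear combinations, it suffices to find polynomials $q$ of degree less than $n$ with $q(0)=\rho'$ and $\limsup\int|q|^2w_c\le\rho'$.

Let $\sigma,\phi,R$ be given by Lemma~\ref{extremal} for $\rho'$. Choose $\eta<1$ with $R<\eta\alpha/\pi$. The map $z\mapsto e^{izt}\in L^2(w_c)$ is analytic on $|\im z|<b$. Since $w_c(t)\le(1+|t|)e^{-c|t|}$, its norm there is at most $C/c$. So in the expansion
\[
e^{izt}=\sum_{r\ge0}\beta(z)^rq_r(t)
\]
the coefficients have norm at most $C/c$. Each $q_r$ is a polynomial of degree at most $r$, and $q_r(0)=1_{r=0}$. Put $q=\int\sigma(u)\sum_{r<n}\beta(u)^rq_r\,du$. Then $q(0)=\rho'$ and, by \eqref{edge},
\[
\|q-\phi\|_{L^2(w_c)}\le\frac{C\rho'}{c}\,\frac{\beta(R)^n}{1-\beta(R)}\to0 .
\]
Since $\int\phi^2w_c\le\int\phi^2w_0=\rho'$, the proof is complete.
\end{proof}

\begin{prop}\label{upper}
$\limsup\E X^2\le\rho$.
\end{prop}

\begin{proof}
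Fix $\rho'>\rho$, and let $\phi,f,R$ be given by Lemma~\ref{extremal} for $\rho'$. Choose $\eta>1$ and $R_1$ with $\eta\alpha/\pi<R_1<R$. Constants $C$ may depend on these choices, but not on $n$.

Let $P_b(x)=b/(\pi(x^2+b^2))$, and let $\gamma(x)=x-f(x)$. The function $\gamma$ is odd and vanishes on $[-R,R]$. Since $\int_{-S}^SxP_b(x-u)\,dx\to u$ as $S\to\infty$, we have pointwise on $\R^n$
\begin{equation}\label{split}
\Sigma u=[f*P_b](u)+\int_\R\gamma(x)\,\delta_x(u)\,dx,\qquad\delta_x(u)=\sum_j\big(P_b(x-u_j)-P_b(x)\big).
\end{equation}
The function $f*P_b$ corresponds to $k(t)=\phi(t)w_0(t)e^{-b|t|}$. As $2b>c$, Lemma~\ref{fock} gives $\|[f*P_b]\|_*^2\le\int\phi^2w_0=\rho'$. By \eqref{varnorm}, it remains to show that the last term in \eqref{split} has norm tending to zero.

Put $s_k=\frac18(R-R_1)(9/8)^k$ for $k\ge0$. Divide $[R,\infty)$ into the intervals $[R_1+8s_k,R_1+9s_k]$, and $(-\infty,-R]$ into their reflections. Let $I$ be one of these intervals, with length $s$ and centre $x_0$. Then $|\gamma|\le Cs$ on $I$. We will prove
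\begin{equation}\label{goal}
\Big\|\int_I\gamma(x)\,\delta_x\,dx\Big\|_*\le C\big(bs^{-1/2}+b^{1/2}s^{-1}\big).
\end{equation}
The sum of these bounds over $I$ is $O(b^{1/2})$, so this will finish the proof.

Let $V(z)=\prod_j(1-u_j/z)$. Computing $V'/V$ gives
\begin{equation}\label{delta}
\delta_x=\frac1{2\pi i}\,\frac{U(x)}{V(x+ib)V(x-ib)},\qquad U(x)=V'(x-ib)V(x+ib)-V(x-ib)V'(x+ib).
\end{equation}
The point is that the numerator is analytic on a scale much larger than $b$, and is therefore small.

Fix a functional $\mathcal L$ as in \eqref{functional} and a bounded function $\omega$ on $I$. Put
\[
\Xi=\int_I\frac{\omega(x)\,dx}{V(x+ib)V(x-ib)},\qquad
\Phi(z_1,z_2)=\mathcal L\big[(V(z_1)V(z_2)-1)\,\Xi\big],
\]
and let $M=(s+\sqrt{s/b})\sup|\omega|$. Write $y_a=|\im z_a|$.

\emph{Step 1.} We show that, for $y_1,y_2\ge b$,
\begin{equation}\label{off}
|\Phi(z_1,z_2)|\le CM\,(1+y_1^{-1})(1+y_2^{-1})\,(y_1^{-1/2}+y_2^{-1/2}).
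\end{equation}
We have $V(z)=e^{[f_z]}$, where $f_z(u)=\log(1-u/z)$. For $\pm\im z\ge b$ this corresponds to $k(t)=\pm ie^{-izt}1_{\pm t<0}$. Hence $(f_z,f_{z'})=0$ for points in opposite half-planes. For points in the same half-plane,
\[
(f_z,f_{z'})=\int_0^\infty e^{-\kappa t}\,\frac{1-e^{-t}}t\,dt=\log(1+1/\kappa),\qquad\kappa=\mp i(z-\overline{z'})-c .
\]
Here $\re\kappa\ge(1-\eta^{-1})(|\im z|+|\im z'|)$. In particular $\re(f_z,f_{z'})\ge0$ and $|(f_z,f_{z'})|\le1/\re\kappa$.

Put $F=f_{z_1}+f_{z_2}$ and $F_x=f_{x+ib}+f_{x-ib}$. Then
\[
\re(F,F_x)\ge0,\qquad e^{(F,F)}\le C(1+y_1^{-1})^2(1+y_2^{-1})^2,\qquad
|e^{(F_x,F_{x'})}|\le2+\frac{C}{b^2+(x-x')^2}.
\]
Lemma~\ref{fock}, applied to the families $-F_x$ and $F-F_x$, gives
\[
\|\Xi\|_*\le CM,\qquad\|e^{[F]}\Xi\|_*\le CM(1+y_1^{-1})(1+y_2^{-1}).
\]
This proves \eqref{off} when $y=\min(y_1,y_2)\le1$. If $y>1$, then $(F,F)$ and $|(F,F_x)|$ are at most $C/y$. So $\|e^{\lambda[F]}\Xi\|_*\le CM$ for complex $|\lambda|\le2\sqrt y$. The Schwarz lemma in $\lambda$ then gives $|\Phi|\le CMy^{-1/2}$.

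\emph{Step 2.} The function $\Phi$ is a polynomial of degree at most $n$ in each of $1/z_1$ and $1/z_2$. So $\beta(z_1)^n\Phi$ is bounded and analytic in $z_1$ on the strip $|\im z_1|\le b$, on whose boundary $|\beta|=1$. If $|\re z_1|\ge R_1$, then $|\beta(z_1)|\ge\beta(R_1)$, and $\beta(R_1)^n\to1$ by \eqref{edge}. For large $n$ the maximum principle gives, at such points of the strip,
\[
|\Phi(z_1,z_2)|\le2\sup_{|\im\zeta|=b}|\Phi(\zeta,z_2)| .
\]
The same holds in the second variable. The right side of \eqref{off} is decreasing in $y_1$ and $y_2$. So \eqref{off} extends, with a larger $C$, to all non-real $z_1,z_2$ with $|\re z_a|\ge R_1$.

\emph{Step 3.} Let $|z_a-x_0|\le4s$ for $a=1,2$. The discs of radius $4s$ about these points lie in $|\re z|\ge R_1$. The mean of $\log^+(s/|\im z|)$ over the boundary of such a disc is bounded by an absolute constant, and $s\ge s_0$. As $\log|\Phi|$ is subharmonic in each variable, averaging the logarithm of \eqref{off} over the two circles gives
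\[
|\Phi(z_1,z_2)|\le CMs^{-1/2}.
\]

\emph{Step 4.} We have $\mathcal L[U(\zeta)\Xi]=(\partial_1-\partial_2)\Phi(\zeta-ib,\zeta+ib)$. Since $\Phi$ is symmetric, $(\partial_1-\partial_2)\Phi$ vanishes on the diagonal. Cauchy's estimates for its second derivatives give, for large $n$,
\[
|\mathcal L[U(\zeta)\Xi]|\le CMb\,s^{-5/2},\qquad|\zeta-x_0|\le s .
\]
In \eqref{delta}, write $U(x)$ as a Cauchy integral over $|\zeta-x_0|=s$. For each $\zeta$ apply the last bound with $\omega(x)=\gamma(x)/(\zeta-x)$, for which $\sup|\omega|\le C$. We obtain
\[
\Big|\mathcal L\int_I\gamma(x)\,\delta_x\,dx\Big|\le Cs\cdot(s+\sqrt{s/b})\,b\,s^{-5/2},
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
With $Y$ as in Proposition~\ref{lower},
\[
0\le\E(X-Y)^2=\E X^2-2\rho'+\E Y^2 .
\]
Letting $\rho'\uparrow\rho$ and using Proposition~\ref{upper}, we see that $\E X^2\to\rho$. With \eqref{ward} this gives the asymptotics of $\Var\langle N\rangle$, of $\E\Var_QN$ and of $\E\rho_n$. By a diagonal argument there are also numbers $a_n\to\rho$ and functions $Y$ such that
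\begin{equation}\label{XY}
Y(\ell+t)=Y(\ell)+ta_n,\qquad\E(X-Y)^2\to0 .
\end{equation}

Apply \eqref{ibp} to $F=e^{i\lambda Y}$, as in Stein's method. This gives $\E[Xe^{i\lambda Y}]=i\lambda a_n\E e^{i\lambda Y}$. So $\varphi(\lambda)=\E e^{i\lambda Y}$ satisfies
\[
|\varphi'(\lambda)+a_n\lambda\varphi(\lambda)|\le\E|X-Y|\to0 .
\]
Hence $Y$, and with it $X$, converges in law to a centred Gaussian of variance $\rho$. Since $\theta\log n\to2\alpha$, this proves (i).

Next, note that $e^{-|t|}\le\Theta(\ell+t)/\Theta(\ell)\le e^{|t|}$. By \eqref{shift}, the relative entropy of the law of $\ell+t$ with respect to that of $\ell$ is
\[
\E\int_0^tX(\ell+r)\,dr\le t^2e^{|t|}\,\E\Theta ,
\]
which is bounded in $n$. By the entropy inequality, $(X-Y)(\ell+t)\to0$ in probability. So \eqref{XY} gives, for each fixed $t$,
\begin{equation}\label{flat}
X(\ell+t)-X(\ell)\to t\rho\qquad\text{in probability}.
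\end{equation}
For $t>0$ the left side lies between $te^{-t}\Theta$ and $te^t\Theta$. Taking $t$ small shows that $\Theta\to\rho$ in probability. As $\Theta\ge0$ and $\E\Theta\to\rho$, the convergence also holds in $L^1$. Thus $\Var_QN=\Theta/\theta\to\infty$ in probability, and (ii) follows from Theorem~\ref{exact}(i) and the Berry--Esseen theorem.

Finally, write $\lambda=4\sinh^2(a/2)$ with $a\ge0$. Then
\[
1+\lambda p_j(1-p_j)=\frac{\cosh\frac12(\ell_j+a)\,\cosh\frac12(\ell_j-a)}{\cosh^2(\ell_j/2)} .
\]
By Theorem~\ref{exact}(iii),
\[
\E e^{-\lambda\rho_n}=\E\prod_j\big(1+\lambda p_j(1-p_j)\big)^{-\theta}
=\E\exp\Big(-\int_0^a\big(X(\ell+t)-X(\ell-t)\big)dt\Big).
\]
The inner integrand is non-negative and increasing in $t$. By \eqref{flat}, the right side tends to $e^{-\rho a^2}$. This proves (iii).
\end{proof}

\section{On the translation-invariant gas}\label{amp}

This section is heuristic, and nothing above depends on it. The kink in the potential has size $O(1/\log n)$, so near the origin the polymers should look like a homogeneous gas of density $\rho$. Two checks support this.

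First, the limit law in Theorem~\ref{limit}(iii) has second moment $\rho^2+\rho/6$. For noise of variance $\kappa$, the replica Bethe ansatz \cite{kardar,ek} predicts a log-partition function per unit area equal to
\[
-\tfrac16\pi^2\rho^3-\tfrac12\kappa\rho^2-\tfrac1{24}\kappa^2\rho .
\]
The mean square of the quenched density should be $-2\partial_\kappa$ of this. At $\kappa=1$ that is again $\rho^2+\rho/6$.

Second, let $K(\rho)=\pi\sqrt{\rho/(1+\pi^2\rho)}$. Let $K_\lambda$ be its value at the density $\alpha^{-1}(c(\log n-\lambda))$, which we expect to hold at distance $e^\lambda$ from the origin. By Taylor's formula for $\alpha^{-1}$, the thermal and sample-to-sample variances in Theorem~\ref{limit} are asymptotic to
\[
\int_0^{\log n}\frac{K_\lambda}{2\pi^2}\,d\lambda\qquad\text{and}\qquad\int_0^{\log n}\frac{(1-K_\lambda^2)^2}{8\pi^2}\,\lambda\,d\lambda .
\]
The first integral identifies $K$ with the ratio $T/T_c$ in the Cardy--Ostlund model. The second suggests that, in a homogeneous gas, $2\pi$ times the height difference at distance $r$ has variance $\frac12(1-K^2)^2\log^2r$. With $K=1-\tau$ the coefficient is $2\tau^2-2\tau^3+\frac12\tau^4$, whose first two terms are the two-loop result of \cite{rlw}. A proof along the present lines would need an extension of Theorem~\ref{exact} to two points.

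\begin{thebibliography}{99}

\bibitem{bl} G. Barraquand and P. Le Doussal. A stationary model of non-intersecting directed polymers. J. Phys. A 56 (2023), 045001.

\bibitem{bcdk} N. Belousov, L. Cherepanov, S. Derkachov and S. Khoroshkin. Calogero--Sutherland hyperbolic system and Heckman--Opdam $\mathfrak{gl}_n$ hypergeometric function. Selecta Math. 32 (2026). arXiv:2508.18864.

\bibitem{bg} A. Borodin and V. Gorin. General $\beta$-Jacobi corners process and the Gaussian free field. Comm. Pure Appl. Math. 68 (2015).

\bibitem{co} J. L. Cardy and S. Ostlund. Random symmetry-breaking fields and the XY model. Phys. Rev. B 25 (1982), 6899.

\bibitem{chhaibi} R. Chhaibi. Beta-gamma algebra identities and Lie-theoretic exponential functionals of Brownian motion. Electron. J. Probab. 20 (2015).

\bibitem{cw} T. Claeys and D. Wang. Random matrices with equispaced external source. Comm. Math. Phys. 328 (2014).

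\bibitem{ch} I. Corwin and A. Hammond. KPZ line ensemble. Probab. Theory Related Fields 166 (2016).

\bibitem{ds} D. Dauvergne and F. Syed. Bulk heights of the KPZ line ensemble. arXiv:2602.06876.

\bibitem{dv} M. Duits and R. Van Peski. The Gamma-disordered Aztec diamond. arXiv:2512.03033.

\bibitem{ek} T. Emig and M. Kardar. Probability distributions of line lattices in random media from the 1D Bose gas. Nuclear Phys. B 604 (2001).

\bibitem{ethier} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{fg} V. Fock and A. Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. Publ. Math. IH\'ES 103 (2006).

\bibitem{gs} C. Garban and A. Sep\'ulveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.

\bibitem{gll} S. Guruswamy, A. LeClair and A. W. W. Ludwig. $gl(N|N)$ super-current algebras for disordered Dirac fermions in two dimensions. Nuclear Phys. B 583 (2000).

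\bibitem{hallnas} M. Halln\"as. Baxter $Q$-operator for the hyperbolic Calogero--Moser system. J. Phys. A 57 (2024), 225203.

\bibitem{hr} M. Halln\"as and S. Ruijsenaars. A recursive construction of joint eigenfunctions for the hyperbolic nonrelativistic Calogero--Moser Hamiltonians. Int. Math. Res. Not. (2015).

\bibitem{kardar} M. Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. Nuclear Phys. B 290 (1987).

\bibitem{lw} C. H. Lun and J. Warren. Continuity and strict positivity of the multi-layer extension of the stochastic heat equation. Electron. J. Probab. 25 (2020).

\bibitem{macdonald} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, 2nd edition. Oxford, 1995.

\bibitem{nica} M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. Electron. J. Probab. 26 (2021).

\bibitem{oo} N. O'Connell and J. Ortmann. Product-form invariant measures for Brownian motion with drift satisfying a skew-symmetry type condition. ALEA 11 (2014).

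\bibitem{osz} N. O'Connell, T. Sepp\"al\"ainen and N. Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. Invent. Math. 197 (2014).

\bibitem{ow} N. O'Connell and J. Warren. A multi-layer extension of the stochastic heat equation. Comm. Math. Phys. 341 (2016).

\bibitem{oy} N. O'Connell and M. Yor. Brownian analogues of Burke's theorem. Stochastic Process. Appl. 96 (2001).

\bibitem{parzen} E. Parzen. Statistical inference on time series by Hilbert space methods, I. Technical report, Stanford University, 1959.

\bibitem{rlw} Z. Ristivojevic, P. Le Doussal and K. J. Wiese. Super-rough phase of the random-phase sine-Gordon model: two-loop results. Phys. Rev. B 86 (2012). arXiv:1204.6221.

\bibitem{td} J. Toner and D. P. DiVincenzo. Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder. Phys. Rev. B 41 (1990), 632.

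\end{thebibliography}

\end{document}
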